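\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Op}{O_{\prec}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{\textbf{\textsc{Mode-Coupling Limits without Disorder for Nonlinear Dynamics of Spherical Harmonics}}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Amit--Roginsky model, whose configurations are spherical harmonics of degree $\ell$ and whose cubic couplings are Wigner $3j$ symbols. Franz and Hertz predicted in 1994 that, as $\ell\to\infty$, its Langevin dynamics obeys the same closed equations as the spherical $3$-spin glass, although the couplings are deterministic. We prove this at every positive temperature and on every bounded time interval, with a polynomial rate. We also prove that the $3j$-coupled version of any finite quadratic system, as in the Mou--Weichman model of turbulence, converges to Kraichnan's direct interaction approximation. The proofs use no perturbation series. They combine Malliavin calculus with a delocalization estimate for $6j$ symbols.

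\begin{itemize}
\item \textbf{Keywords and Phrases:} Spherical Harmonics, Amit--Roginsky Model, Cugliandolo--Kurchan Equations, Direct Interaction Approximation, Malliavin Calculus
\item \textbf{AMS Classification:} 82C31; 60H07, 60B20, 33C55, 82C44
\end{itemize}
\end{abstract}

\section{Introduction}

Much of the theory of turbulence and of glasses rests on one approximate closure for correlation and response functions, known as the direct interaction approximation \cite{Kr} or the mode-coupling approximation (see \cite{BCKM}). It becomes exact in some mean-field models with random couplings. The best understood case is the spherical $p$-spin glass. Its equations were found by Crisanti, Horner and Sommers \cite{CHS} and by Cugliandolo and Kurchan \cite{CK}, and were proved by Ben Arous, Dembo and Guionnet \cite{BDG}; for the hard spherical constraint see \cite{DGM}, \cite{Se}.

Real glasses and fluids have no random couplings, and this has led to a search for deterministic models with the same behaviour (\cite{BM}, \cite{MPR}). Amit and Roginsky \cite{AR} argued that Wigner $3j$ symbols of large spin can replace a random tensor. Their construction was applied to the Navier--Stokes equations by Mou and Weichman \cite{MW}, and to interface growth in \cite{DMKB}. Franz and Hertz \cite{FH} used it to predict that a model without disorder follows exactly the dynamical equations of the $3$-spin glass.

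These derivations discard diagrams from a formal series. The bounds on single diagrams were supported by special cases and numerics (see \cite{BD}), and such bounds would not by themselves control the dynamics (see Remark \ref{crystal}). The rigorous dynamical mean-field limits that we know for deterministic couplings concern matrices, that is, pair interactions: see \cite{WZF}, \cite{GJKP} for iterative algorithms and \cite{FMWW} for Langevin dynamics. Here we prove the predictions for the cubic $3j$ interaction. Since there is no disorder to average over, the Gaussian analysis takes place in the initial condition and the thermal noise.

\subsection{Main results}

We begin with notation. For a matrix or operator, $\|A\|$ is the operator norm and $\|A\|_p$ the unnormalized Schatten norm. The space $\mathbb M$ of real $N\times N$ matrices carries the Hilbert--Schmidt inner product. Constants $K$ do not depend on $N$ and may change from line to line. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(N^{-k})$ for every $k$.

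Let $\ell\ge2$ be even and $N=2\ell+1$. Let $Y_1,\dots,Y_N$ be a real orthonormal basis of spherical harmonics of degree $\ell$, for the uniform probability measure on $\mathbb S^2$. Put
\[
J_{ijk}=c_\ell\int_{\mathbb S^2}Y_iY_jY_k\ ,\qquad\text{where $c_\ell>0$ is fixed by }\sum_{i,j,k}J_{ijk}^2=N\ .
\]
In the usual complex basis, this tensor is $\pm\sqrt N$ times the $3j$ symbol. We write $J_i=(J_{ijk})_{j,k}$, $J(x)=\sum_ix_iJ_i$ and $J(x,y)=J(x)y$. The central object is the self-adjoint operator
\[
\Psi:\mathbb M\to\mathbb M\ ,\qquad \Psi(A)=\sum_kJ_kAJ_k\ .
\]
The squares of its $N^2$ eigenvalues add up to $N$. Our first result, proved in \S3, says that nearly all of this sum comes from eigenvalues of size at most $N^{-1/2+\varepsilon}$.

\begin{prop}\label{spec}
For $0<\varepsilon\le\frac14$, the eigenvalues $\lambda$ of $\Psi$, counted with multiplicity, satisfy
\[
\sum_{|\lambda|>N^{\varepsilon-1/2}}\lambda^2\le K_\varepsilon N^{1-\varepsilon/2}\ .
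\]
\end{prop}

The Hamiltonian of the model is
\[
H(x)=-\frac16\,J(x,x)\cdot x=-\frac{c_\ell}6\int_{\mathbb S^2}\Big(\sum_ix_iY_i\Big)^3 .
\]
For $\beta>0$, its Langevin dynamics on the sphere $|x|^2=N$ is
\begin{equation}\label{lang}
dx_t=\Pi_{x_t}\big(dB_t-\beta\nabla H(x_t)\,dt\big)-\frac{N-1}{2N}\,x_t\,dt\ ,\qquad \Pi_x=I-\frac{xx^\top}N\ .
\end{equation}
Here $B$ is a Brownian motion in $\R^N$, and $x_0$ is uniform and independent of $B$. The Cugliandolo--Kurchan equations for $p=3$ read, for $t\ge s\ge0$,
\begin{align}
\partial_tR(t,s)&=-\mu(t)R(t,s)+\beta^2\int_s^tC(t,u)R(t,u)R(u,s)\,du\ ,\label{eqR}\\
\partial_tC(t,s)&=-\mu(t)C(t,s)+\beta^2\int_0^tC(t,u)R(t,u)C(u,s)\,du+\frac{\beta^2}2\int_0^sC(t,u)^2R(s,u)\,du\ ,\label{eqC}\\
\mu(t)&=\frac12+\frac{3\beta^2}2\int_0^tC(t,u)^2R(t,u)\,du\ ,\label{eqmu}
\end{align}
with $C$ symmetric and $C(s,s)=R(s,s)=1$. By \cite[Proposition 1.1 and Lemma 2.3]{DGM}, they have a unique locally bounded solution, which is nonnegative and locally Lipschitz on $\{t\ge s\ge0\}$. In \S4 and \S5 we prove the following.

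\begin{theorem}\label{main}
For all $\beta,T>0$, with overwhelming probability, each of
\[
\frac{x_t\cdot x_s}N-C(t,s)\ ,\qquad \frac{x_t\cdot B_s}N-\int_0^{s\wedge t}R(t,u)\,du\ ,\qquad \frac{H(x_t)}N+\frac\beta2\int_0^tC(t,u)^2R(t,u)\,du
\]
has absolute value at most $N^{-1/33}$ for all $s,t\le T$, and $\sup_{t\le T}\|\nabla^2H(x_t)\|\le K\sqrt{\log N}$.
\end{theorem}

Results on the limiting equations now transfer to the deterministic model. For instance, \cite[Theorem 1.3]{DGM} gives the schematic mode-coupling equation of supercooled liquids.

\begin{cor}
For small $\beta$, the limit $\phi(s)=\lim_{t\to\infty}\lim_{\ell\to\infty}x_{t+s}\cdot x_t/N$ exists almost surely and solves $\phi'(s)=-\frac12\phi(s)-\beta^2\int_0^s\phi(u)^2\phi'(s-u)\,du$.
\end{cor}

\begin{remark}\label{crystal}
The landscape of $H$ is very unlike that of the spin glass. By \cite[\S3.7]{Ed} and Stirling's formula,
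\[
\begin{pmatrix}\ell&\ell&\ell\\ \ell&-\ell/2&-\ell/2\end{pmatrix}^2=\frac{(2\ell)!\,((3\ell/2)!)^2}{(3\ell+1)!\,\ell!\,((\ell/2)!)^2}\asymp\ell^{-3/2}\ .
\]
Polarization then gives $\min H\le-cN^{5/4}$ and $\max\|\nabla^2H\|\ge cN^{1/4}$ on the sphere, for some $c>0$. With Gaussian couplings these quantities have order $N$ and $1$, and the resulting uniform Lipschitz bound is an ingredient of \cite{BDG}. Here we must show that the dynamics avoids the deep ordered states, as a supercooled liquid avoids the crystal.
\end{remark}

We next consider general quadratic systems. Fix $n\ge1$, real numbers $Q_{abc}=Q_{acb}$, and real $n\times n$ matrices $\sigma$, $\sigma_0$ and $\Lambda(t)$, the last continuous in $t$. Let $y^1,\dots,y^n\in\R^N$ solve
\begin{equation}\label{sys}
dy^a_t=\Big(\sum_b\Lambda_{ab}(t)y_t^b+\frac12\sum_{b,c}Q_{abc}J(y_t^b,y_t^c)\Big)dt+\sum_b\sigma_{ab}\,dW_t^b\ ,\qquad y_0^a=\sum_b(\sigma_0)_{ab}\,g^b\ ,
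\end{equation}
where the standard Gaussian vectors $g^b$ and Brownian motions $W^b$ are independent. The direct interaction equations for $n\times n$ matrices $C,R$ are, for $t\ge s$,
\begin{equation}\label{dia}
\begin{aligned}
\partial_tR(t,s)&=\Lambda(t)R(t,s)+\int_s^t\Sigma(t,u)R(u,s)\,du\ ,\\
\partial_tC(t,s)&=\Phi(t,s):=\Lambda(t)C(t,s)+\int_0^t\Sigma(t,u)C(u,s)\,du+\int_0^s\Delta(t,u)R(s,u)^\top du\ ,\\
\tfrac d{dt}C(t,t)&=\Phi(t,t)+\Phi(t,t)^\top+\sigma\sigma^\top .
\end{aligned}
\end{equation}
Here $R(s,s)=I$, $C(0,0)=\sigma_0\sigma_0^\top$, $C(s,t)=C(t,s)^\top$, and
\[
\Sigma_{ab}=\sum_{c,d,e,f}Q_{acd}Q_{efb}C_{cf}R_{de}\ ,\qquad\Delta_{ab}=\frac12\sum_{c,d,e,f}Q_{acd}Q_{bef}C_{ce}C_{df}\ .
\]
In \S6 we prove the following.

\begin{theorem}\label{general}
Suppose that \eqref{dia} has a continuous solution up to time $T$. Then, with overwhelming probability, the solution of \eqref{sys} exists on $[0,T]$ and
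\[
\max_{a,b}\sup_{s,t\le T}\big|y_t^a\cdot y_s^b/N-C_{ab}(t,s)\big|\le N^{-1/33}\ .
\]
\end{theorem}

\begin{remark}
Theorem \ref{general} applies to the $3j$-coupled version of any Galerkin truncation of the Euler or Navier--Stokes equations, with or without white forcing. It also covers the formulation of \cite{FH}, which has a complex field and a deterministic multiplier. For this take $n=2$, $\sigma=\sigma_0=I$, $\Lambda=-\mu I$, and $Q$ symmetric with $Q_{122}=-Q_{111}=\beta/\sqrt2$, $Q_{112}=Q_{222}=0$. Then \eqref{dia} reduces to \eqref{eqR}--\eqref{eqmu}. We make no claim about infinitely many modes, or about aging of the limiting equations as $t\to\infty$. The exponent $1/33$ is not optimized.
\end{remark}

\section{Background}

\subsection{Gaussian calculus}

Let $\omega$ be an isonormal process over a Hilbert space $\mathfrak H$, let $\tilde\omega$ be an independent copy, and put $\omega_\rho=\rho\omega+\sqrt{1-\rho^2}\,\tilde\omega$. Let $F,G\in\mathbb D^{1,2}$ take values in a Euclidean space $V$. We view the Malliavin derivative $DF$ as a random operator $\mathfrak H\to V$. The covariance identity of the Stein--Malliavin method (see \cite[\S2.8--2.9]{NP}) takes the form
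\begin{equation}\label{cov}
\frac d{d\rho}\,\E\langle F(\omega),G(\omega_\rho)\rangle=\E\tr\big(DF(\omega)\,DG(\omega_\rho)^*\big)\ ,\qquad0\le\rho\le1\ .
\end{equation}
We use three further standard facts. If $V=\R$ and $\|DF\|\le L$, then
\begin{equation}\label{conc}
\mathbb P(|F-\E F|>uL)\le2e^{-u^2/2}\ .
\end{equation}
For any seminorm $q$ on $V$, the Maurey--Pisier inequality \cite[Theorem 2.2]{Pi} states that
\begin{equation}\label{MP}
\E\,q(F-\E F)\le\tfrac\pi2\,\E\,q(\zeta)\ ,
\end{equation}
where $\zeta$, given $\omega$, is centred Gaussian with covariance $DF\,DF^*$. Finally, a centred Gaussian $N\times N$ matrix $Y$ satisfies \cite[Theorem 4.1.1]{Tr}
\begin{equation}\label{NCK}
\E\|Y\|\le\big(2\log(2N)\max\{\|\E YY^\top\|,\|\E Y^\top Y\|\}\big)^{1/2}\ .
\end{equation}

\subsection{The $3j$ tensor}

The addition formula gives $\sum_{i,j,k}(\int Y_iY_jY_k)^2=\frac12N^3\int_{-1}^1P_\ell^3$, where $P_\ell$ is the Legendre polynomial; this is the variance computation for the cubic functional in \cite[\S3]{MR}. The last integral is positive for even $\ell$, so $c_\ell$ is well defined.

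The group $SO(3)$ acts on $\R^N$ by orthogonal matrices $O$, absolutely irreducibly, and $J(Ox)=OJ(x)O^\top$. By Schur's lemma, a random vector with invariant law has mean zero. Likewise, a random matrix with conjugation invariant law has
\[
\E A=\tau(A)I\ ,\qquad\text{where }\tau(A):=N^{-1}\E\tr A\ .
\]
The same lemma gives $\tr J_iJ_j=\delta_{ij}$. Hence $\|J(x)\|_2=|x|$, $\Psi(I)=I$ and $\|\Psi\|_2^2=\sum_{i,j}(\tr J_iJ_j)^2=N$.

Define $\Psi_A(A')=\sum_{j,k}A_{jk}J_jA'J_k$ and
\[
\Theta(A_1,A_2,A_3)=\tr\big(A_1^\top\Psi_{A_3}(A_2)\big)=\sum J_{ijk}J_{i'j'k'}(A_1)_{ii'}(A_2)_{jj'}(A_3)_{kk'}\ .
\]
The form $\Theta$ is symmetric, so $\Psi_A(A')=\Psi_{A'}(A)$. We claim that
\begin{equation}\label{twist}
\|\Psi_A(A')\|\le\|A\|\,\|A'\|\ ,\qquad\|\Psi_A\|_4\le\|A\|\,\|\Psi\|_4\ .
\end{equation}
The first bound follows from $u\cdot\Psi_A(A')v=\tr(J(u)AJ(v)A'^\top)$. It shows that the eigenvalues of $\Psi$ lie in $[-1,1]$. For the second, let $\mathsf t_{ijkl}=\tr(J_iJ_jJ_kJ_l)$. The operator $\Psi_A$ is self-adjoint on $\mathbb M$, and
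\[
\tr\Psi_A^4=\langle\mathsf t,A^{\otimes4}\mathsf t\rangle\le\|A\|^4|\mathsf t|^2=\|A\|^4\tr\Psi^4\ .
\]

\section{On the spectrum of $\Psi$}

\subsection{Proof of Proposition \ref{spec}}

\begin{proof}
The space $\mathbb M$ splits into components of spin $L=0,\dots,N-1$ and dimension $2L+1$. On each of them $\Psi\cong\sum_kJ_k\otimes J_k$ acts as a scalar $\lambda_L$. Consider the symmetric orthogonal matrix of $6j$ symbols \cite[Ch.~6]{Ed}
\[
\mathsf W_{L,k}=\sqrt{(2L+1)(2k+1)}\begin{Bmatrix}\ell&\ell&L\\ \ell&\ell&k\end{Bmatrix},\qquad0\le L,k\le N-1\ .
\]
By the formula for the scalar product of two tensor operators \cite[(7.1.6)]{Ed}, $|\lambda_L|$ is proportional to the modulus of the symbol with $k=\ell$. Since $\lambda_0=1$, we get
\[
p_L:=\mathsf W_{L,\ell}^2=(2L+1)\lambda_L^2/N\ ,\qquad\sum_Lp_L=1\ .
\]
For our spins, the Schulten--Gordon recurrence \cite{SG} reads
\begin{equation}\label{rec}
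\alpha_{L+1}\mathsf W_{L+1,k}+\gamma_L\mathsf W_{L,k}+\alpha_L\mathsf W_{L-1,k}=e_k\mathsf W_{L,k}\ ,
\end{equation}
where $\alpha_0=\alpha_N=0$ and
\[
\alpha_L=\frac{L(1-L^2/N^2)}{\sqrt{4L^2-1}}\ ,\qquad\gamma_L=1-\frac{L^2+L+1}{N^2}\ ,\qquad e_k=\frac{2k(k+1)}{N^2}\ .
\]
Let $\delta=N^{-\varepsilon}$ and $\mathcal B=\{L:\delta\le e_L\le\frac32-\delta\}$. We may assume that $N$ is large.

\emph{Step 1: the eigenvalues in $\mathcal B$ are small.} We use a Tur\'an-type quadratic form. Put $a_L=\mathsf W_{L,\ell}$, $a_N=0$, $d_L=\gamma_L-e_\ell$ and
\[
I_L=\alpha_L(a_L^2+a_{L-1}^2)+d_La_La_{L-1}\ .
\]
Multiplying \eqref{rec}, with $k=\ell$, by $a_{L+1}-a_{L-1}$ gives
\[
I_{L+1}-I_L=(\alpha_{L+1}-\alpha_L)(a_L^2+a_{L+1}a_{L-1})+(d_{L+1}-d_L)a_La_{L+1}\ .
\]
For $L\ge\sqrt N$, both differences of coefficients are $O(1/N)$. Since $I_N=0$ and $\sum a_L^2=1$, it follows that $|I_L|\le K/N$ in this range, which contains $\mathcal B$. In the same range,
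\[
2\alpha_L-|d_L|=\min\{\tfrac12,\tfrac32-e_L\}+O(1/N)\ .
\]
So for $L\in\mathcal B$ we have $I_L\ge\delta p_L/4$, and also $2L+1\ge\sqrt\delta N$. Therefore $\lambda_L^2\le K\delta^{-3/2}/N<N^{2\varepsilon-1}$.

\emph{Step 2: the complement of $\mathcal B$ has small mass.} Let $\mathsf A$ be the Jacobi matrix in \eqref{rec}, extended by zero to $\mathbb Z$. As $\mathsf W$ is symmetric, $(e^{i\theta\mathsf A})_{\ell\ell}=\sum_kp_ke^{i\theta e_k}$. Let $\mathsf A_0$ be the Jacobi matrix on $\mathbb Z$ with diagonal entries $\frac34$ and off-diagonal entries $\frac38$. Its spectral measure at any site is the arcsine law on $[0,\frac32]$.

The entries of $\mathsf A-\mathsf A_0$ in row $L$ are $O((1+|L-\ell|)/N)$. Parseval's identity gives $\sum_L|L-\ell|^2|(e^{i\theta\mathsf A_0})_{L\ell}|^2\le\theta^2$. By Duhamel's formula,
\[
\big|(e^{i\theta\mathsf A}-e^{i\theta\mathsf A_0})_{\ell\ell}\big|\le K(1+\theta^2)/N\ .
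\]
Take a smooth $f$ with $1_{[2\delta,3/2-2\delta]}\le f\le1_{[\delta,3/2-\delta]}$ and $\int|f^{(4)}|\le K\delta^{-3}$. Then $\int|\hat f(\theta)|(1+\theta^2)\,d\theta\le K\delta^{-3}$, and Fourier inversion yields
\[
\sum_{L\notin\mathcal B}p_L\le K\sqrt\delta+K\delta^{-3}/N\le KN^{-\varepsilon/2}\ .
\]
Multiplying by $N$ and using Step 1 completes the proof.
\end{proof}

\subsection{Consequences for random matrices}

Let $\Psi^\varepsilon$ be the spectral part of $\Psi$ with $|\lambda|>N^{\varepsilon-1/2}$. Let $Y=\Psi^\varepsilon(Z)$, where $Z$ has independent standard Gaussian entries. The law of $Y$ is conjugation invariant, so Proposition \ref{spec} gives
\begin{equation}\label{Y}
\E YY^\top=\E Y^\top Y=N^{-1}\|\Psi^\varepsilon\|_2^2\,I\le KN^{-\varepsilon/2}I\ .
\end{equation}
By Cauchy--Schwarz, $|\Psi^\varepsilon(A)v|^2\le\|A\|_2^2\,\E|Yv|^2$ for every vector $v$. Take $\varepsilon=\frac14$ and note that $J(x)^2=\Psi(xx^\top)$. With $\kappa:=N^{-1/32}$, we obtain
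\begin{equation}\label{three}
\|\Psi\|_4\le KN^{1/4}\kappa\ ,\qquad\|\Psi(A)\|\le K\kappa^2\|A\|_2\ ,\qquad\|J(x)\|\le K\kappa|x|\ .
\end{equation}

From now on $M=(\log N)^{2/3}$. We write $a\prec b$, or $a=\Op(b)$, if $|a|\le e^{KM}b$ for large $N$, uniformly in all time and interpolation parameters. Note that $e^{KM}=N^{o(1)}$.

Our Gaussian space will consist of finitely many independent pairs $(g,W)$, with $g$ standard Gaussian and $W$ a Brownian motion in $\R^N$. Rotations act on all of them at once. A random matrix $A\in\mathbb D^{1,2}$ is called \emph{regular} if $A(O\omega)=OA(\omega)O^\top$ and, almost surely,
\[
\|A\|\prec1\ ,\qquad\|DA\|\prec1\ ,\qquad\|DA\|_2\prec\sqrt N\ .
\]
Regularity is preserved by transposition, by products of boundedly many factors, and by integration against deterministic measures of mass $\prec1$.

\begin{lemma}\label{fact}
If $A_1,A_2,A_3$ are regular, then
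\[
N^{-1}\E\,\Theta(A_1,A_2,A_3)=\tau(A_1)\tau(A_2)\tau(A_3)+\Op(\kappa)\ .
\]
\end{lemma}

\begin{proof}
By \eqref{cov} and Schur's lemma,
\[
\E\,\Theta(A_1,A_2,A_3)-\tau(A_1)\E\,\Theta(I,A_2,A_3)=\int_0^1\E\tr\big[(\Psi_{A_3}DA_2+\Psi_{A_2}DA_3)\,DA_1(\omega_\rho)^*\big]d\rho\ .
\]
Interpolation gives $\|DA_j\|_{8/3}\prec N^{3/8}$. By H\"older's inequality with exponents $4,\frac83,\frac83$, together with \eqref{twist} and \eqref{three}, the right side is $\Op(N\kappa)$. Repeat the argument for the triple $(A_2,A_3,I)$, and use $\Theta(I,A_3,I)=\tr A_3$.
\end{proof}

\begin{lemma}\label{small}
If $A$ is regular and $\E\|A\|_2\prec N^{1/2-1/400}$, then $\E\|\Psi(A)\|=o(1)$.
\end{lemma}

\begin{proof}
Take $\varepsilon=1/500$. First, $\E\|(\Psi-\Psi^\varepsilon)(A)\|\le N^{\varepsilon-1/2}\E\|A\|_2=o(1)$. Second, $\|\Psi^\varepsilon(\E A)\|=|\tau(A)|=o(1)$. For the remaining part apply \eqref{MP}. As $DA\,DA^*\le e^{2KM}\mathrm{Id}$, we can add a conditionally independent centred Gaussian to $\zeta$ so that the sum has the law of $e^{KM}Z$. Jensen's inequality, \eqref{NCK} and \eqref{Y} give
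\[
\E\|\Psi^\varepsilon(A-\E A)\|\prec\E\|Y\|\prec N^{-\varepsilon/4}\ .\qedhere
\]
\end{proof}

\section{The mode-coupling equations for a truncated dynamics}

\subsection{The truncation}

We first pass to additive noise. For $y\ne0$ put
\[
r(y)=\frac{|y|}{\sqrt N}\ ,\quad h(y)=\frac{J(y,y)\cdot y}N\ ,\quad m(y)=\frac12+\frac{\beta h(y)}{2r(y)^5}\ ,\quad b^*(y)=\frac{\beta J(y,y)}{2r(y)^3}-m(y)y\ .
\]
Let $dy_t^*=b^*(y_t^*)\,dt+dW_t$ with $y_0^*=g$, and write $r_t=r(y_t^*)$. Since $b^*(y)\cdot y=-|y|^2/2$, the process $|y^*|$ has the law of the norm of a stationary Ornstein--Uhlenbeck process. In particular it never vanishes or explodes. It\^o's formula shows that
\begin{equation}\label{clock}
\vartheta(t)=\int_0^tr_u^{-2}du\ ,\qquad x_{\vartheta(t)}=y_t^*/r_t\ ,\qquad B_{\vartheta(t)}=\int_0^tr_u^{-1}dW_u
\end{equation}
define a solution of \eqref{lang}.

Let $\mathcal K=\{y:\|J(y)\|\le M,\ \frac12\le r(y)\le2\}$. Define $\mathcal K'$ in the same way with $2M,\frac14,4$. We have
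\[
J(y,y)-J(z,z)=J(y+z)(y-z)\ .
\]
Hence on $\mathcal K'$ the functions $h$ and $m$ are $KMN^{-1/2}$-Lipschitz, and $b^*$ is $KM$-Lipschitz. Extend $b^*$ from $\mathcal K'$ to $\R^N$ by Kirszbraun's theorem. Glue it to a sufficiently fine mollification of itself, using a smooth cutoff supported inside $\mathcal K'$, and average over $SO(3)$. The result is a smooth, equivariant, $KM$-Lipschitz field $b$ that equals $b^*$ near $\mathcal K$. Let
\[
dy_t=b(y_t)\,dt+dW_t\ ,\qquad y_0=g\ .
\]

Here $\omega=(g,W)$ is isonormal over $L^2([0,T],\nu;\R^N)$, where $\nu=\delta_0+du$. We have
\[
Dy_t[\varphi]=\int_{[0,t]}\mathcal U(t,u)\varphi(u)\,\nu(du)\ ,\qquad\partial_t\mathcal U(t,s)=b'(y_t)\,\mathcal U(t,s)\ ,\quad\mathcal U(s,s)=I\ ,
\]
so $\|Dy_t\|\prec1$. By equivariance, $\E y_t=0$.

If $f$ is a Lipschitz function of one or two of the vectors $y_t,W_s$, then w.o.p.
\begin{equation}\label{unif}
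f-\E f\prec\operatorname{Lip}(f)\qquad\text{for all times in $[0,T]$ at once.}
\end{equation}
To see this, apply \eqref{conc} with $u=e^M$ on a grid of mesh $N^{-4}$. Between grid points, $y$ and $W$ move by at most $1$, both w.o.p. and in mean. All variables below have second moments bounded by a power of $N$. We may therefore ignore the complement of a w.o.p. event inside an expectation.

We shall work up to the deterministic time
\[
T_N=\sup\{t\le T:\ \E\|J(y_s)\|\le M/2\text{ for all }s\le t\}\ ,
\]
which is positive for large $N$ by \eqref{NCK}. Fix a smooth $1$-Lipschitz function $\xi$, bounded by $2M$ and equal to the identity on $[-M,M]$. For $s\le t\le T_N$ set
\[
\bar\mu(t)=\tfrac12+\tfrac\beta2\,\E h(y_t)\ ,\qquad X_t=\xi(J(y_t))\ ,\qquad\partial_tU(t,s)=(\beta X_t-\bar\mu(t))U(t,s)\ ,\quad U(s,s)=I\ .
\]

\begin{lemma}\label{good}
The matrices $X_t$ and $U(t,s)$ are regular. W.o.p., for all $s\le t\le T_N$,
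\[
y_t=y_t^*\in\mathcal K\ ,\qquad|r_t-1|+|m(y_t)-\bar\mu(t)|\prec N^{-1/2}\ ,\qquad\|\mathcal U(t,s)-U(t,s)\|_2\prec1\ .
\]
\end{lemma}

\begin{proof}
The argument for \eqref{unif} applies to the Ornstein--Uhlenbeck process and gives $r_t-1\prec N^{-1/2}$. By \eqref{three} and \eqref{unif}, w.o.p. $\|J(y_t)\|\le M/2+1$ on $[0,T_N]$. The processes $y$ and $y^*$ agree until they leave $\mathcal K$, and these two bounds prevent them from leaving before $T_N$. Applying \eqref{unif} to a Lipschitz extension of $h|_{\mathcal K}$ gives the bound on $m(y_t)-\bar\mu(t)$. Also $|\bar\mu|\le KM$.

On $\mathcal K$, the Jacobian $b'(y)$ equals $\beta r^{-3}J(y)-mI$ plus a matrix of rank at most two and norm at most $KM$. Hence w.o.p. $\|b'(y_t)-\beta X_t+\bar\mu(t)I\|_2\prec1$, and Duhamel's formula gives the last bound.

The map $y\mapsto\xi(J(y))$ is $1$-Lipschitz from $\R^N$ to $\mathbb M$. So $DX_t$ has norm $\prec1$ and rank at most $N$, and $X_t$ is regular. Finally, $\|U(t,s)\|\prec1$ and
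\begin{equation}\label{DU}
DU(t,s)[\varphi]=\beta\int_s^tU(t,u)\,DX_u[\varphi]\,U(u,s)\,du\ ,
\end{equation}
so $U(t,s)$ is regular too.
\end{proof}

\subsection{The closure}

We need several coupled copies of the dynamics. On a space with finitely many independent noises $\omega_k$, call $\omega'=\sum_kc_k\omega_k$ a \emph{replica} if $\sum_kc_k^2=1$. Call $y_t(\omega')$ a \emph{position} if $\omega'$ is a replica and $t\le T_N$. For two replicas, the matrix
\begin{equation}\label{G}
G(t,s)=\int_{[0,t\wedge s]}U(t,u;\omega')\,U(s,u;\omega'')^\top\nu(du)
\end{equation}
is regular. By Lemma \ref{good}, w.o.p.
\begin{equation}\label{GG}
\|Dy_t(\omega')\,Dy_s(\omega'')^*-G(t,s)\|_2\prec1\ .
\end{equation}
The next lemma takes the place of the integration by parts in the disorder used in \cite{BDG}.

\begin{lemma}\label{SD}
Let $z,z_\alpha$ be positions, let $P,P_\alpha,P_\alpha'$ be regular, and let $\pi$ be a deterministic signed measure of total variation $\prec1$. Suppose that w.o.p., for all $\varphi$,
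\[
DP[\varphi]=\int P_\alpha\,J(Dz_\alpha[\varphi])\,P_\alpha'\,\pi(d\alpha)\ .
\]
Then
\[
\tau(J(z)P)=\int\frac{\E[z\cdot z_\alpha]}N\,\tau(P_\alpha)\tau(P_\alpha')\,\pi(d\alpha)+\Op(\kappa)\ .
\]
The same holds for complex matrices with regular real and imaginary parts.
\end{lemma}

\begin{proof}
Apply \eqref{cov}, on the whole Gaussian space, to the vectors $(\tr J_iP)_i$ and $z$. Since $\E z=0$, we get, up to a negligible error,
\[
\E\tr(J(z)P)=\int\!\int_0^1\E\,\Theta(P_\alpha'^\top,P_\alpha,\Gamma_{\alpha,\rho})\,d\rho\,\pi(d\alpha)\ ,\qquad\Gamma_{\alpha,\rho}=Dz(\omega_\rho)\,Dz_\alpha(\omega)^*\ .
\]
By the chain rule, $\Gamma_{\alpha,\rho}=c\,Dy_t(\omega')Dy_s(\omega'')^*$, where $|c|\le1$ and $\omega',\omega''$ are replicas on the doubled space. By \eqref{GG}, it is w.o.p. a regular matrix plus an error $E$ with $\|E\|_2\prec1$. By \eqref{twist}, this error changes $\Theta$ by $\Op(\sqrt N)$, and it changes the trace by $\Op(\sqrt N)$ as well. Now use Lemma \ref{fact} and the identity $\int_0^1\tau(\Gamma_{\alpha,\rho})\,d\rho=\E[z\cdot z_\alpha]/N$, which is again \eqref{cov}. The argument extends to complex matrices by multilinearity.
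\end{proof}

Put $\bar C(t,s)=\E[y_t\cdot y_s]/N$ and $\bar R(t,s)=\tau(U(t,s))$.

\begin{prop}\label{close}
For $s\le t\le T_N$, the differences $\bar C-C$, $\bar R-R$ and $\bar\mu-\mu$ are $\Op(\kappa)$.
\end{prop}

\begin{proof}
W.o.p. we have $X_u=J(y_u)$ and $DX_u[\varphi]=J(Dy_u[\varphi])$ for all $u\le T_N$. So \eqref{DU} and Lemma \ref{SD} give
\[
\tau(X_tU(t,s))=\beta\int_s^t\bar C(t,u)\bar R(t,u)\bar R(u,s)\,du+\Op(\kappa)\ .
\]
Thus $(\bar C,\bar R,\bar\mu)$ satisfies \eqref{eqR} up to $\Op(\kappa)$.

Let $G_\rho$ be the matrix \eqref{G} for the replicas $\omega$ and $\omega_\rho$. Write $y^\rho,U^\rho$ for the objects driven by $\omega_\rho$, and put $\bar C_\rho(t,s)=\E[y_t\cdot y_s^\rho]/N$. Then $\bar C_0=0$ and $\bar C_1=\bar C$. By \eqref{cov} and \eqref{GG},
\[
\partial_\rho\bar C_\rho=\tau(G_\rho)+\Op(\kappa)\ ,\qquad\frac{\E[J(y_t,y_t)\cdot y_s]}N=2\int_0^1\tau\big(J(y_t)G_\rho(t,s)\big)\,d\rho+\Op(\kappa)\ .
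\]
Differentiate $G_\rho$ with respect to $(\omega,\tilde\omega)$. By \eqref{DU} and Fubini's theorem, w.o.p.
\[
DG_\rho(t,s)=\beta\int_0^tU(t,u)J(Dy_u)G_\rho(u,s)\,du+\beta\int_0^sG_\rho(t,u)J(Dy_u^\rho)U^\rho(s,u)^\top du\ .
\]
By Lemma \ref{SD}, $\tau(J(y_t)G_\rho(t,s))$ equals
\[
\beta\int_0^t\bar C(t,u)\bar R(t,u)\,\partial_\rho\bar C_\rho(u,s)\,du+\beta\int_0^s\bar C_\rho(t,u)\,\partial_\rho\bar C_\rho(t,u)\,\bar R(s,u)\,du+\Op(\kappa)\ .
\]
Both integrands are exact derivatives in $\rho$. Therefore
\begin{equation}\label{triple}
\frac{\E[J(y_t,y_t)\cdot y_s]}N=2\beta\int_0^t\bar C(t,u)\bar R(t,u)\bar C(u,s)\,du+\beta\int_0^s\bar C(t,u)^2\bar R(s,u)\,du+\Op(\kappa)\ .
\end{equation}
For $s=t$, this is \eqref{eqmu} up to $\Op(\kappa)$. For $s<t$ we have $\partial_t\bar C(t,s)=\E[b(y_t)\cdot y_s]/N$. By Lemma \ref{good}, w.o.p. $|b(y_t)-\frac\beta2J(y_t,y_t)+\bar\mu(t)y_t|\prec1$. So \eqref{triple} also gives \eqref{eqC} up to $\Op(\kappa)$. Moreover $\bar R(s,s)=1$ and $\bar C(s,s)=1+\Op(\kappa)$.

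Let $d(t)$ be the supremum of $|\bar C-C|+|\bar R-R|$ over pairs of times at most $t$. This function is continuous. While $d(t)\le1$, all terms in the equations are bounded by constants, and $|\bar\mu(t)-\mu(t)|\le Kd(t)+\Op(\kappa)$. Subtracting the integrated equations gives
\[
d(t)\le\Op(\kappa)+K\int_0^td(u)\,du\ .
\]
By Gronwall's lemma, $d$ never reaches $1$, and $d(T_N)\prec\kappa$.
\end{proof}

\section{Removing the truncation}

A direct use of \eqref{MP} bounds $\E\|J(y_t)\|$ only by $e^{KM}$, far above the threshold $M/2$. We improve on this by showing that few eigenvalues are large, and then discarding them with Lemma \ref{small}. The first step is the classical resolvent argument for the semicircle law (see \cite{PS}).

\begin{lemma}\label{few}
Let $z$ be a position with $v=\E|z|^2/N\le K$. The expected number of eigenvalues of $X=\xi(J(z))$ with modulus at least $1+4\sqrt v$ is $\Op(N^{1-1/200})$.
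\end{lemma}

\begin{proof}
Let $\eta=N^{-1/200}$ and $\zeta=E+i\eta$, where $1+4\sqrt v\le|E|\le2M$. Put $S=(X-\zeta)^{-1}$ and $\mathsf s=\tau(S)$. The real and imaginary parts of $\eta^2S$ are regular, and w.o.p. $DS=-SJ(Dz)S$. Lemma \ref{SD}, applied to $P=\eta^4S$, gives
\[
1+\zeta\mathsf s=\tau(XS)=-v\mathsf s^2+e\ ,\qquad e\prec\eta^{-4}\kappa\ .
\]
In particular $e=o(\eta^2)$. Let $w=\zeta+v\mathsf s$. Then $\Im w\ge\eta$ and $\mathsf s=-(1-e)/w$, so
\[
\Im\mathsf s=\frac{\Im w}{|w|^2}+o(\eta)\ ,\qquad\Big(1-\frac v{|w|^2}\Big)\Im w=\eta(1+o(1))\ .
\]
The second relation forces $|w|>\sqrt v$. Hence $|w|\ge|\zeta|-2v/|w|\ge1+2\sqrt v$, and the two relations give $\Im\mathsf s\le2\eta$.

The expected number of eigenvalues in $[E-\eta,E+\eta]$ is at most $2N\eta\Im\mathsf s\le4N\eta^2$. The relevant part of the spectrum is covered by $KM/\eta$ such intervals.
\end{proof}

\begin{prop}\label{norm}
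We have $\E\|J(y_t)\|\le K\sqrt{\log N}$ for $t\le T_N$. Consequently $T_N=T$ for large $N$.
\end{prop}

\begin{proof}
If $\zeta$ is a centred Gaussian vector with covariance $A$, then $\E J(\zeta)^2=\Psi_A(I)=\Psi(A)$. Hence \eqref{MP} and \eqref{NCK} give
\begin{equation}\label{key}
\E\|J(y_t)\|\le K\sqrt{\log N}\,\big(\E\|\Psi(Dy_tDy_t^*)\|\big)^{1/2}\ .
\end{equation}
Let $G=G(t,t)$, with both replicas equal to $\omega$. By \eqref{GG} and \eqref{three}, $\E\|\Psi(Dy_tDy_t^*-G)\|=o(1)$.

Let $\xi^\circ$ be smooth, $1$-Lipschitz, bounded by $8$, and equal to the identity on $[-7,7]$. Define $U^\circ$ and $G^\circ$ like $U$ and $G$, with $X_u^\circ=\xi^\circ(X_u)$ in place of $X_u$. These matrices are regular. Proposition \ref{close} and $\mu\ge\frac12$ give $\bar\mu\ge0$. Therefore
\[
\|\Psi(G^\circ)\|\le\|G^\circ\|\le(1+T)e^{16\beta T}\ ,
\]
a bound that does not involve $M$.

Since $\bar C(u,u)\le2$, Lemma \ref{few} gives $\E\|X_u-X_u^\circ\|_2\prec N^{1/2-1/400}$. By Duhamel's formula, the same bound holds for $G-G^\circ$. So $\E\|\Psi(G-G^\circ)\|=o(1)$ by Lemma \ref{small}. Inserting the three estimates in \eqref{key} proves the first claim. The second follows because $\E\|J(y_t)\|$ is continuous in $t$, and $K\sqrt{\log N}<M/2$ for large $N$.
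\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use the preceding results with horizon $T+1$. W.o.p., the quantities $y_t\cdot y_s/N$, $y_t\cdot W_s/N$ and $h(y_t)$ coincide with functions of Lipschitz constant $\prec N^{-1/2}$. By \eqref{unif}, they are uniformly within $\Op(N^{-1/2})$ of their means. These means are
\[
\bar C(t,s)\ ,\qquad\int_0^{s\wedge t}\tau(\mathcal U(t,u))\,du\ ,\qquad\frac{2\bar\mu(t)-1}\beta\ ,
\]
the second by Gaussian integration by parts. By Lemma \ref{good} and Proposition \ref{close}, they are within $\Op(\kappa)$ of
\[
C(t,s)\ ,\qquad\int_0^{s\wedge t}R(t,u)\,du\ ,\qquad3\beta\int_0^tC(t,u)^2R(t,u)\,du\ .
\]
Also $\sup_t\|J(y_t)\|\le K\sqrt{\log N}$ w.o.p., by Proposition \ref{norm}, \eqref{three} and \eqref{unif}.

It remains to undo the time change \eqref{clock}. W.o.p. we have $y=y^*$ and $|r_t-1|+|\vartheta(t)-t|\prec N^{-1/2}$. Each coordinate of $B_{\vartheta(t)}-W_t$ is a continuous local martingale whose bracket is w.o.p. $\prec N^{-1}$. The exponential martingale inequality gives $\sup_t|B_{\vartheta(t)}-W_t|\prec1$ w.o.p. The three limits are Lipschitz in time, $H=-Nh/6$, and $\nabla^2H(x)=-J(x)$. Since $e^{KM}\kappa\le N^{-1/33}$ for large $N$, the theorem follows.
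\end{proof}

\section{General quadratic systems}

No gradient structure was used in \S4.2 or in Proposition \ref{norm}. We now apply those arguments block by block.

\begin{proof}[Proof of Theorem \ref{general}]
Repeated indices in $\{1,\dots,n\}$ are summed.

\emph{Truncation.} The quadratic part of the drift is $KM$-Lipschitz on the compact set $\{\max_a\|J(y^a)\|\le2M\}$. Modify it outside $\mathcal K=\{\max_a\|J(y^a)\|\le M\}$ as in \S4.1, and let $y$ now denote the modified process. Define $T_N$ using $\max_a\E\|J(y_s^a)\|$. By \eqref{three} and \eqref{unif}, w.o.p. $y$ stays in $\mathcal K$, and so solves \eqref{sys}, up to time $T_N$.

Put $X_t^c=\xi(J(y_t^c))$. Let $U(t,s)$ be the propagator of the block matrix with blocks $\Lambda_{ad}(t)I+Q_{acd}X_t^c$. W.o.p. it is exactly the Jacobian of the flow. Define
\[
G(t,s)=\int_{[0,t\wedge s]}U(t,u;\omega')\,(\varsigma(u)\otimes I)\,U(s,u;\omega'')^\top\nu(du)\ ,
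\]
where $\varsigma(0)=\sigma_0\sigma_0^\top$ and $\varsigma(u)=\sigma\sigma^\top$ for $u>0$. The blocks of $U$ and $G$ are regular, as in Lemma \ref{good}, and w.o.p. $Dy_t^a(\omega')Dy_s^b(\omega'')^*=G_{ab}(t,s)$. Hence Lemmas \ref{SD} and \ref{few} hold, with the same proofs, for the positions $y_t^a(\omega')$.

\emph{Closure.} Put $\bar R_{ab}=\tau(U_{ab})$, $\bar C^\rho_{ab}(t,s)=\E[y_t^a\cdot y_s^{b,\rho}]/N$ and $\bar C=\bar C^1$. Let $\bar\Sigma$ be formed from $\bar C,\bar R$, and $\bar\Delta^\rho$ from $\bar C^\rho$. For the replicas $\omega,\omega_\rho$ we have $\partial_\rho\bar C^\rho_{ab}=\tau(G_{ab})+\Op(\kappa)$, and w.o.p.
\begin{align*}
DU_{db}(t,s)&=Q_{efk}\int_s^tU_{de}(t,u)J(Dy_u^f)U_{kb}(u,s)\,du\ ,\\
DG_{db}(t,s)&=Q_{efk}\int_0^tU_{de}(t,u)J(Dy_u^f)G_{kb}(u,s)\,du+Q_{kef}\int_0^sG_{df}(t,u)J(Dy_u^{e,\rho})U^\rho_{bk}(s,u)^\top du\ .
\end{align*}
Since $Q$ is symmetric in its last two indices, $Q_{acd}Q_{kef}\bar C^\rho_{ce}\,\partial_\rho\bar C^\rho_{df}=\partial_\rho\bar\Delta^\rho_{ak}$. So Lemma \ref{SD} gives, up to $\Op(\kappa)$,
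\begin{align*}
Q_{acd}\,\tau\big(X_t^cU_{db}(t,s)\big)&=\int_s^t\big(\bar\Sigma(t,u)\bar R(u,s)\big)_{ab}\,du\ ,\\
Q_{acd}\,\tau\big(X_t^cG_{db}(t,s)\big)&=\partial_\rho\Big(\int_0^t\bar\Sigma(t,u)\bar C^\rho(u,s)\,du+\int_0^s\bar\Delta^\rho(t,u)\bar R(s,u)^\top du\Big)_{ab}\ .
\end{align*}
The first identity yields the first equation in \eqref{dia}. By \eqref{cov}, the integral over $\rho\in[0,1]$ of the left side of the second is
\[
\frac1{2N}\,Q_{acd}\,\E[J(y_t^c,y_t^d)\cdot y_s^b]+\Op(\kappa)\ .
\]
With It\^o's formula, this yields the other two equations. Thus $(\bar C,\bar R)$ solves \eqref{dia} up to $\Op(\kappa)$, with the exact initial values. The Gronwall argument of Proposition \ref{close} gives $\bar C-C\prec\kappa$ up to time $T_N$.

\emph{Removing the truncation.} The variances $\E|y_t^a|^2/N$ are now bounded by a constant $v_0$. Repeat the proof of Proposition \ref{norm} for each $y^a$, with $\xi^\circ$ equal to the identity on $[-1-4\sqrt{v_0},1+4\sqrt{v_0}]$ and bounded by $2+4\sqrt{v_0}$. As $\Lambda$ is bounded, $\|G^\circ\|\le K$. Lemmas \ref{few} and \ref{small} handle the diagonal blocks of $G-G^\circ$. We obtain $\E\|J(y_t^a)\|\le K\sqrt{\log N}$, and hence $T_N=T$.

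Finally, $y^a\cdot z^b/N$ is $KMN^{-1/2}$-Lipschitz for $y,z\in\mathcal K$. An application of \eqref{unif} completes the proof.
\end{proof}

\end{document}
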